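\documentclass[11pt]{article}
\usepackage{amsfonts,latexsym,amssymb,amsmath,cite}

\newcommand{\qed}{\hphantom{.}\hfill $\Box$\medbreak}
\newcommand{\proof}{\noindent{\bf Proof \ }}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{construction}[theorem]{Construction}

\begin{document}

\begin{center}
{\Large\bf Constructions for finite projective planes containing an arbitrary finite partial plane}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vskip12pt

\noindent {\bf Abstract:} Maximum rank distance (MRD) codes whose nonzero codewords are invertible give rise to finite projective planes. Erd\H{o}s and Welsh asked in the 1970s whether every finite partial plane, or partial linear space, can be embedded in a finite projective plane. This paper answers the question in the affirmative. Via a staircase of traces along a chain of subfields, a construction is presented for MRD codes of Kantor--Williams type whose codewords take prescribed values at arbitrarily many places. It is used to embed any partial plane with $v$ points, $N$ incidences and no empty line in a semifield plane of order $2^{3^Nd}$, for every odd $d\geq 4v^3$. As consequences, every finite projective plane is a proper subplane of a finite semifield plane of even order, and every set of mutually orthogonal Latin squares can be embedded in a complete set.

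\vskip12pt

\section{Introduction}

A {\em partial plane}, also called a {\em partial linear space}, is a system of points and lines in which two distinct points lie on at most one common line. Any collection of points and lines of a projective plane is a partial plane. Conversely, Hall \cite{hall} showed in 1943 that every partial plane can be extended to a projective plane, by adjoining the missing joins and intersections again and again. In general this process does not stop, and it produces an infinite plane from a finite partial plane.

Erd\H{o}s \cite{erdos} and Welsh \cite{welsh} independently asked whether every finite partial plane can be embedded in a {\em finite} projective plane. Equivalently, is every finite bipartite graph without $4$-cycles an induced subgraph of the incidence graph of a finite projective plane? The analogous questions for Steiner systems and for orthogonal Latin squares were settled in the 1970s \cite{treash,ganter,lindner}. There the block size, or the number of squares, stays fixed while the structure grows. A projective plane leaves no such room, since its line size determines its number of points. The closest earlier result that we know is due to Moorhouse and Williford \cite{mw}, who embedded every finite partial linear space in a finite translation net. Their net is not known to extend to a plane. For the role of the question in model theory, see \cite{ck}.

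This paper proves that the answer is yes. We treat the question as a problem on maximum rank distance (MRD) codes. A linear MRD code of $n\times n$ matrices with minimum distance $n$ defines a plane, and each required incidence prescribes the value of one codeword at one vector. So we need MRD codes with many prescribed entries.

When the prescribed entries are zeros, this is the subject of Ferrers diagram rank-metric codes. Liu, Chang and Feng \cite[Section 3.2]{lcf}, extending \cite{egrw}, build a generator matrix one step at a time in the shape of a staircase, so that each new step leaves the earlier ones intact. Chains of subfields are used for Ferrers diagrams by Zhang and Ge \cite{zg}. We use a staircase of traces in the semifields of Kantor and Williams \cite{kw}, which have one free parameter for each member of a chain of subfields, and we spend one step of the staircase on each incidence. No theorem on Ferrers diagram codes is needed in the proofs.

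In Section 2, we fix the notation and review the known constructions, including the semifields from \cite{kw}. In Section 3, we construct MRD codes with prescribed entries (see Construction \ref{con:prescribed}). In Section 4.1, we show that the incidences of any partial plane can be prescribed in this way, which gives the embedding theorem (see Theorem \ref{thm:main}). Sections 4.2 and 4.3 contain applications to subplanes, Latin squares and configuration theorems.

\section{Preliminaries}

Let $\mathbb F_q$ be the finite field of order $q$, and let $[v]$ denote $\{0,1,\ldots,v-1\}$. The rows and columns of a $v\times v$ matrix $\mathbf S$ are indexed by $[v]$, and its entries are written $\mathbf S(a,b)$. The Desarguesian projective plane of order $q$ is denoted by ${\rm PG}(2,q)$.

\subsection{Partial planes}

A {\em partial plane} is a triple $\Gamma=(\mathcal P,\mathcal L,\mathcal I)$, where $\mathcal P$ is a set of {\em points}, $\mathcal L$ is a set of {\em lines} and $\mathcal I\subseteq \mathcal P\times\mathcal L$ is a set of {\em flags}, such that two distinct points are incident with at most one common line. We write $a\in\ell$ for $(a,\ell)\in\mathcal I$. A line with no points is {\em empty}.

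A {\em projective plane} is a partial plane in which any two points lie on a line, any two lines have a common point, and there are four points no three of which are collinear. It has {\em order} $s$ if each line has $s+1$ points.

An {\em embedding} of $\Gamma$ in a projective plane $\Pi$ consists of an injection from $\mathcal P$ to the points of $\Pi$ and an injection from $\mathcal L$ to the lines of $\Pi$, such that $a\in\ell$ if and only if the image of $a$ lies on the image of $\ell$. Thus both incidence and non-incidence are preserved.

\subsection{MRD codes and semifield planes}

An MRD$[n\times n,n]_2$ code is an $n$-dimensional subspace of $\mathbb F_2^{n\times n}$ in which every nonzero matrix has rank $n$. Let $F=\mathbb F_{2^n}$. A multiplication $*$ on $F$ defines a {\em presemifield} if it is additive in each variable and $x*w=0$ implies $x=0$ or $w=0$. The maps $x\mapsto x*w$, $w\in F$, then form an MRD$[n\times n,n]_2$ code, and every such code arises in this way (cf. \cite{ckww}).

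Given a presemifield, take $F\times F$ as the set of points. Take as lines the sets $\{x\}\times F$ for $x\in F$, and
$$L(w,c)=\{(x,\;x*w+c):x\in F\}\qquad {\rm for}\ w,c\in F.$$
Left and right multiplications by a nonzero element are additive and injective, hence bijective. So two points with different first coordinates lie on exactly one line $L(w,c)$, and two lines $L(w,c)$ and $L(w',c')$ with $w\neq w'$ meet in exactly one point. This is therefore an affine plane. Adding the line at infinity gives a projective plane $\Pi(*)$ of order $2^n$, called a {\em semifield plane}. It is a translation plane.

\subsection{Known constructions}

This section collects the earlier results against which ours should be compared. Only Theorem \ref{thm:kw} is used later in a proof.

\subsubsection{Embeddings in infinite planes and in finite nets}

\begin{theorem}{\rm \cite{hall}}\label{thm:hall}
Every partial plane can be embedded in a projective plane, which may be infinite.
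\end{theorem}

A {\em translation net} has as points the vectors of a space of dimension $2e$, and as lines the cosets of a family of $e$-dimensional subspaces that pairwise meet in zero. It is an affine translation plane when these subspaces cover the space.

\begin{theorem}{\rm \cite{mw}}\label{thm:mw}
Every finite partial linear space can be embedded in a finite translation net.
\end{theorem}

It is also shown in \cite{mw} that Andr\'e nets of bounded dimension do not contain all finite partial linear spaces. The following count shows that an embedding theorem based on translation planes cannot have polynomial order.

\begin{lemma}\label{lem:limit}
Let $s$ be a prime power and $v=s^2+s+1$. If every partial plane with $v$ points and $v$ lines can be embedded in a translation plane of order at most $Q$, then $\log_2Q\geq\sqrt{(s+1)/19}$.
\end{lemma}

\proof A finite translation plane has order $p^e$ for a prime $p$. Its points and lines can be represented by subspaces of $\mathbb F_p^{2e+1}$, with inclusion as incidence \cite{bb}. For $p^e\leq Q$ there are at most $p^{(2e+1)^2}\leq 2^{9(\log_2Q)^2}$ such subspaces, and there are at most $Q$ choices of $p^e$. Hence at most
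$$Q\cdot 2^{18v(\log_2Q)^2}\leq 2^{19v(\log_2Q)^2}$$
incidence relations on $v$ labelled points and $v$ labelled lines can be embedded. On the other hand, each of the $2^{v(s+1)}$ sets of flags of ${\rm PG}(2,s)$ defines a partial plane. \qed

\subsubsection{Semifields from chains of subfields}

Let $F=F_0\supseteq F_1\supseteq F_2\supseteq\cdots$ be subfields of $F=\mathbb F_{2^n}$, where $n$ is odd. Let $T_i:F\longrightarrow F_i$ be the trace map, so that $T_0$ is the identity. The map $T_i$ is $F_i$-linear. Since all degrees are odd, we have
\begin{equation}\label{eq:trace}
T_i(z)=z\ \ {\rm for}\ z\in F_i,\qquad T_j\circ T_i=T_j\ \ {\rm for}\ i\leq j,\qquad T_i(z^2)=T_i(z)^2.
\end{equation}

\begin{theorem}{\rm (Kantor and Williams \cite{kw})}\label{thm:kw}
Let $n$ be odd and $\mathbb F_{2^n}=F\supseteq F_1\supseteq\cdots\supseteq F_N$ be a chain of fields. For any $\zeta_1,\ldots,\zeta_N\in F$, the multiplication
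\begin{equation}\label{eq:kw}
x*w=xw^2+\sum_{i=1}^N\bigl(T_i(\zeta_ix)\,w+\zeta_i\,T_i(xw)\bigr)
\end{equation}
defines a presemifield on $F$.
\end{theorem}

To keep the paper self-contained, the short proof is reproduced in Appendix \ref{app-A}. What matters for us is that each $\zeta_i$ ranges over the whole of $F$, however small $F_i$ is.

\section{Constructions for MRD codes with prescribed entries}

Let $N$ be a positive integer, $d$ be an odd positive integer and $n=3^Nd$. From now on we use the chain
$$F=F_0=\mathbb F_{2^n},\qquad F_i=\mathbb F_{2^{3^{N+1-i}}}\quad {\rm for}\ 1\leq i\leq N+1.$$
Write $E=F_1$, so that $[F:E]=d$. Set
$$\ip{x}{y}=T_1(xy)\qquad{\rm for}\ x,y\in F.$$
This is a nondegenerate symmetric $E$-bilinear form on $F$. For an $E$-subspace $X$ of $F$, let $X^\perp$ be the $E$-subspace $\{y\in F:\ip{y}{x}=0\ {\rm for\ all}\ x\in X\}$.

\subsection{Construction from a staircase of traces}

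\begin{lemma}\label{lem:stair}
There exist distinct elements $\beta_1,\ldots,\beta_N\in E\setminus\{0,1\}$ such that
$$\bigl(T_i(\beta_j)\bigr)_{1\leq i,j\leq N}=
\left(\begin{array}{cccc}
\beta_1&\beta_2&\cdots&\beta_N\\
 &\beta_2&\cdots&\beta_N\\
 & &\ddots&\vdots\\
 & & &\beta_N
\end{array}\right),$$
that is, $T_i(\beta_j)=\beta_j$ for $i\leq j$ and $T_i(\beta_j)=0$ for $i>j$.
\end{lemma}

\proof Since $|F_j|>|F_{j+1}|$, we can choose a nonzero $\beta_j\in F_j$ with $T_{j+1}(\beta_j)=0$. We now use (\ref{eq:trace}). If $i\leq j$, then $\beta_j\in F_i$, so $T_i(\beta_j)=\beta_j$. If $i>j$, then $T_i(\beta_j)=T_i(T_{j+1}(\beta_j))=0$.

As $T_{j+1}$ fixes $F_{j+1}$ pointwise, $\beta_j\notin F_{j+1}$. The field $F_{j+1}$ contains $0,1,\beta_{j+1},\ldots,\beta_N$, so $\beta_j$ differs from all of them. \qed

Fix such elements $\beta_1,\ldots,\beta_N$ for the rest of the paper.

\begin{construction}\label{con:prescribed}
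Let $X$ be an $E$-subspace of $F$. For $1\leq j\leq N$, let $u_j\in X$ and $w_j,z_j\in F$ satisfy
\begin{itemize}
\item[$(1)$] $\ip{u_j}{w_j}=\beta_j$,
\item[$(2)$] $z_j+u_jw_j^2\in X^\perp$.
\end{itemize}
Set $\eta_0=0$, and for $1\leq j\leq N$ set
$$\eta_j=\beta_j^{-1}(z_j+u_jw_j^2),\qquad \zeta_j=\eta_j+\eta_{j-1}.$$
Then $(\ref{eq:kw})$ defines a presemifield, and hence an MRD$[n\times n,n]_2$ code, such that
\begin{itemize}
\item[$(a)$] $u_j*w_j=z_j$ for $1\leq j\leq N$,
\item[$(b)$] $\ip{x*w}{x'}=\ip{xw^2}{x'}$ for all $x,x'\in X$ and $w\in F$.
\end{itemize}
\end{construction}

\proof The multiplication defines a presemifield by Theorem \ref{thm:kw}. Since $\beta_j\in E$, Condition $(2)$ shows that all $\eta_j$, and so all $\zeta_j$, lie in $X^\perp$. Thus for $x\in X$ and $1\leq i\leq N$ we have $T_i(\zeta_ix)=T_i(\ip{\zeta_i}{x})=0$. Also $T_i(xw)=T_i(\ip{x}{w})$. Therefore
\begin{equation}\label{eq:onX}
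x*w=xw^2+\sum_{i=1}^N\zeta_i\,T_i(\ip{x}{w})\qquad{\rm for}\ x\in X,\ w\in F.
\end{equation}
The sum in (\ref{eq:onX}) is an $E$-linear combination of the $\zeta_i$, so it lies in $X^\perp$. This proves $(b)$.

By (\ref{eq:onX}), Condition $(1)$ and Lemma \ref{lem:stair},
$$u_j*w_j=u_jw_j^2+\beta_j(\zeta_1+\cdots+\zeta_j)=u_jw_j^2+\beta_j\eta_j=z_j.$$
This proves $(a)$. \qed

\begin{remark}
The elements $u_j$ need not be distinct, and neither need the $w_j$. Conditions $(1)$ and $(2)$ involve only inner products with elements of $X$. In particular, they do not forbid linear relations among the values $z_j$. Such relations are forced by the cycles of a partial plane.
\end{remark}

\subsection{Realization of symmetric matrices}

To apply Construction \ref{con:prescribed}, we need a space $X$ on which these inner products can be chosen freely. As in \cite[Section 3.1]{lcf}, we obtain independence from powers of one element whose exponents stay below the degree of the extension.

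\begin{lemma}\label{lem:realize}
Let $v\geq 1$ and $d\geq 4v^3$. There exist distinct $x_0,\ldots,x_{v-1}\in F$ with the following properties.
\begin{itemize}
\item[$(1)$] For any $e_0,\ldots,e_{v-1}\in E$, there is $y\in F$ such that $\ip{y}{x_b}=e_b$ for all $b\in[v]$.
\item[$(2)$] For any symmetric matrix $\mathbf S\in E^{v\times v}$, there is $w\in F$ such that $\ip{x_aw^2}{x_b}=\mathbf S(a,b)$ for all $a,b\in[v]$. Any such $w$ satisfies $\ip{x_a}{w}^2=\mathbf S(a,a)$.
\end{itemize}
\end{lemma}

\proof Let $(1,\theta,\ldots,\theta^{d-1})$ be a basis of $F$ over $E$. For $a\in[v]$, set $s_a=a+2va^2$ and $x_a=\theta^{s_a}$. The $s_a$ are distinct and less than $2v^3$, so the $x_a$ are linearly independent over $E$. Since the form is nondegenerate, $(1)$ follows.

Because $a+b<2v$, the integer $s_a+s_b$ determines $a+b$ and $a^2+b^2$, and hence the unordered pair $\{a,b\}$. Moreover $s_a+s_b<d$. So the products $x_ax_b$ with $a\leq b$ are linearly independent over $E$, and there is $t\in F$ with $\ip{t}{x_ax_b}=\mathbf S(a,b)$ for all $a\leq b$. By symmetry this holds for all $a$ and $b$. Let $w$ be the square root of $t$ in $F$. Then $\ip{x_aw^2}{x_b}=\ip{t}{x_ax_b}=\mathbf S(a,b)$. Finally, by (\ref{eq:trace}), $\ip{x_a}{w}^2=T_1(x_a^2w^2)=\mathbf S(a,a)$. \qed

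\section{Finite projective planes from partial planes}

\subsection{The embedding theorem}

Let $\Gamma=([v],\mathcal L,\mathcal I)$ be a finite partial plane with $N\geq 1$ flags and no empty line. List its flags in any order as $(a_1,\ell_1),\ldots,(a_N,\ell_N)$. Let $d\geq 4v^3$ be odd, and keep the notation of Section 3.

We shall send a point $a$ to a point $(x_a,y_a)$, and a line $\ell$ to a line $L(m_\ell,c_\ell)$. A flag $(a,\ell)$ then requires $x_a*m_\ell=y_a+c_\ell$. First we choose the inner products of these elements. For $a,b\in[v]$ and $\ell\in\mathcal L$, define
$$g(a,\ell)=\left\{\begin{array}{ll}
\beta_j^2,&{\rm if}\ (a,\ell)=(a_j,\ell_j);\\
0,&{\rm if}\ a\notin\ell,
\end{array}\right.$$
and
$$h(a,b)=\left\{\begin{array}{ll}
g(b,\ell),&{\rm if}\ a\neq b\ {\rm and}\ \ell\ {\rm is\ a\ line\ containing}\ a\ {\rm and}\ b;\\
0,&{\rm if}\ a=b\ {\rm or\ no\ line\ contains}\ a\ {\rm and}\ b.
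\end{array}\right.$$
The function $h$ is well defined because two distinct points lie on at most one line. This is the only place where the axiom of a partial plane is used.

\begin{lemma}\label{lem:matrices}
For each $\ell\in\mathcal L$, there exists a symmetric matrix $\mathbf S_\ell\in E^{v\times v}$ such that
\begin{itemize}
\item[$(1)$] $\mathbf S_\ell(a,b)=h(a,b)+g(b,\ell)$ for all $a\in\ell$ and $b\in[v]$,
\item[$(2)$] $\mathbf S_\ell(a,a)=g(a,\ell)$ for $a\in\ell$, and $\mathbf S_\ell(a,a)=1$ for $a\notin\ell$.
\end{itemize}
\end{lemma}

\proof Define the diagonal by $(2)$. For $a\neq b$, set
$$\mathbf S_\ell(a,b)=\left\{\begin{array}{ll}
h(a,b),&{\rm if}\ a\in\ell\ {\rm and}\ b\notin\ell;\\
h(b,a),&{\rm if}\ a\notin\ell\ {\rm and}\ b\in\ell;\\
0,&{\rm otherwise}.
\end{array}\right.$$
Then $\mathbf S_\ell$ is symmetric. To check $(1)$, let $a\in\ell$. If $b=a$, both sides equal $g(a,\ell)$, as $h(a,a)=0$. If $b\neq a$ and $b\in\ell$, then $h(a,b)=g(b,\ell)$, so both sides are zero. If $b\notin\ell$, then $g(b,\ell)=0$, so both sides equal $h(a,b)$. \qed

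\begin{example}
Let $\Gamma$ be the triangle with lines $\ell=\{0,1\}$, $\ell'=\{1,2\}$ and $\ell''=\{0,2\}$. List its flags as $(0,\ell),(1,\ell),(1,\ell'),(2,\ell'),(0,\ell''),(2,\ell'')$. Then
$$\bigl(h(a,b)\bigr)=\left(\begin{array}{ccc}
0&\beta_2^2&\beta_6^2\\
\beta_1^2&0&\beta_4^2\\
\beta_5^2&\beta_3^2&0
\end{array}\right),\qquad
\mathbf S_\ell=\left(\begin{array}{ccc}
\beta_1^2&0&\beta_6^2\\
0&\beta_2^2&\beta_4^2\\
\beta_6^2&\beta_4^2&1
\end{array}\right).$$
Adding $(g(b,\ell))_{b\in[3]}=(\beta_1^2,\beta_2^2,0)$ to the first two rows of $(h(a,b))$ gives the first two rows of $\mathbf S_\ell$.
\end{example}

\begin{construction}\label{con:embed}
Let $x_0,\ldots,x_{v-1}$ be as in Lemma $\ref{lem:realize}$, and let $X$ be their span over $E$. By that lemma, choose $y_a\in F$ for $a\in[v]$, and $c_\ell,m_\ell\in F$ for $\ell\in\mathcal L$, such that for all $a,b\in[v]$ and $\ell\in\mathcal L$,
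\begin{equation}\label{eq:choice}
\ip{y_a}{x_b}=h(a,b),\qquad \ip{c_\ell}{x_b}=g(b,\ell),\qquad \ip{x_am_\ell^2}{x_b}=\mathbf S_\ell(a,b).
\end{equation}
Then the elements
$$u_j=x_{a_j},\qquad w_j=m_{\ell_j},\qquad z_j=y_{a_j}+c_{\ell_j}\qquad(1\leq j\leq N)$$
satisfy the conditions of Construction $\ref{con:prescribed}$. If $*$ is the resulting multiplication, then
$$a\longmapsto(x_a,y_a),\qquad \ell\longmapsto L(m_\ell,c_\ell)$$
is an embedding of $\Gamma$ in $\Pi(*)$.
\end{construction}

\proof By Lemma \ref{lem:realize}$(2)$, $\ip{x_a}{m_\ell}^2=\mathbf S_\ell(a,a)$. Squaring is injective on $E$, so Lemma \ref{lem:matrices}$(2)$ gives
\begin{equation}\label{eq:slopes}
\ip{x_a}{m_\ell}=\left\{\begin{array}{ll}
\beta_j,&{\rm if}\ (a,\ell)=(a_j,\ell_j);\\
1,&{\rm if}\ a\notin\ell.
\end{array}\right.
\end{equation}
In particular, Condition $(1)$ of Construction \ref{con:prescribed} holds. For a flag $(a,\ell)$ and any $b\in[v]$, (\ref{eq:choice}) and Lemma \ref{lem:matrices}$(1)$ give
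$$\ip{y_a+c_\ell+x_am_\ell^2}{x_b}=h(a,b)+g(b,\ell)+\mathbf S_\ell(a,b)=0.$$
So Condition $(2)$ holds as well. It remains to check three properties.

$\bullet$ {\em Incidence.} If $a\in\ell$, then $x_a*m_\ell=y_a+c_\ell$ by Construction \ref{con:prescribed}$(a)$. Hence $(x_a,y_a)$ lies on $L(m_\ell,c_\ell)$.

$\bullet$ {\em Non-incidence.} If $a\notin\ell$, then by Construction \ref{con:prescribed}$(b)$,
$$\ip{x_a*m_\ell}{x_a}=\mathbf S_\ell(a,a)=1,$$
whereas
$$\ip{y_a+c_\ell}{x_a}=h(a,a)+g(a,\ell)=0.$$
Hence $x_a*m_\ell\neq y_a+c_\ell$, and $(x_a,y_a)$ does not lie on $L(m_\ell,c_\ell)$.

$\bullet$ {\em Injectivity.} The $x_a$ are distinct, so distinct points have distinct images. Let $\ell\neq\ell'$ be lines. Since $\ell$ is not empty, there is a flag $(a,\ell)=(a_j,\ell_j)$. By (\ref{eq:slopes}), $\ip{x_a}{m_\ell}=\beta_j$, while $\ip{x_a}{m_{\ell'}}$ is either $1$ or $\beta_{j'}$ for some $j'\neq j$. By Lemma \ref{lem:stair} these values differ. So $m_\ell\neq m_{\ell'}$, and the two lines have distinct images. \qed

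\begin{theorem}\label{thm:main}
Every finite partial plane can be embedded in a finite projective plane. More precisely, a partial plane with $v$ points, $N\geq 1$ flags and no empty line can be embedded in a semifield plane of order $2^{3^Nd}$ for every odd $d\geq 4v^3$.
\end{theorem}

\proof The second statement is Construction \ref{con:embed}. Given an arbitrary finite partial plane, adjoin an empty line if it has no lines, and then place one new point on each empty line. The result is a finite partial plane to which the second statement applies. Its embedding restricts to an embedding of the original partial plane. \qed

\begin{remark}
Theorem $\ref{thm:main}$ gives Theorem $\ref{thm:hall}$ for finite partial planes, with a finite plane as the result. It also implies Theorem $\ref{thm:mw}$, because all image points and lines lie in the affine part of $\Pi(*)$, which is a translation net. Taking $d$ to be a power of $3$ shows that any given finite partial plane can be embedded in a plane of order $2^{3^t}$ for all sufficiently large $t$.
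\end{remark}

\subsection{New planes from old}

If a projective plane is embedded in another one, then its image is a subplane, since it contains the join of any two of its points and the intersection of any two of its lines.

\begin{corollary}\label{cor:subplanes}
Let $\Pi_1,\ldots,\Pi_r$ be finite projective planes of arbitrary orders. For all sufficiently large $t$, there exists a semifield plane of order $2^{3^t}$ which contains each $\Pi_i$ as a proper subplane.
\end{corollary}

\proof The disjoint union of $\Pi_1,\ldots,\Pi_r$ is a partial plane. Apply Construction \ref{con:embed} with $d$ a power of $3$. The subplanes are proper because they do not contain the line at infinity. \qed

\begin{example}\label{eg:five}
The plane ${\rm PG}(2,5)$ has $v=31$ points and $N=186$ flags. Since $4\cdot31^3=119164<3^{11}$, we can take $d=3^{11}$. Thus ${\rm PG}(2,5)$ is a subplane of a semifield plane of order $2^{3^{197}}$.
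\end{example}

\begin{remark}
Subplanes of order $2$ in planes of odd order go back to Neumann {\rm\cite{neumann}}. Caliskan and Moorhouse {\rm\cite{cm}} found subplanes of order $3$ in Hughes planes whose order is prime to $3$. We know of no earlier example of a subplane of order greater than $3$ in a finite plane of coprime order. By Corollary $\ref{cor:subplanes}$, every odd prime power is the order of such a subplane.
\end{remark}

\subsection{Latin squares and configuration theorems}

A set of $s-1$ mutually orthogonal Latin squares (MOLS) of order $s$ is called {\em complete}. We say that MOLS $A_1,\ldots,A_r$ are {\em embedded} in a set of larger MOLS if, up to renaming rows, columns and symbols, they are the upper left corners of $r$ of the larger squares. Lindner \cite{lindner} embedded mutually orthogonal partial Latin squares in the same number of finite MOLS. We can now reach a complete set.

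\begin{corollary}\label{cor:mols}
Every set of MOLS of finite order can be embedded in a complete set of MOLS of finite order.
\end{corollary}

\proof Let $A_1,\ldots,A_r$ be MOLS of order $k$, with rows, columns and symbols in $[k]$. Each cell has $r+2$ coordinates: its row, its column and its $r$ entries. Two distinct cells agree in at most one coordinate.

Take as points the $k^2$ cells and $r+2$ further points $\infty_i$, $i\in[r+2]$. For $i\in[r+2]$ and $e\in[k]$, let the line $\ell_{i,e}$ consist of $\infty_i$ and the cells whose $i$-th coordinate is $e$. Let one more line $\ell_\infty$ consist of all the $\infty_i$. This is a partial plane. By Theorem \ref{thm:main}, it is embedded in a projective plane of some finite order $s$.

Delete the image of $\ell_\infty$ and its points. We obtain an affine plane of order $s$ which contains all the cells, and in which the $\infty_i$ correspond to $r+2$ distinct parallel classes. Label the lines of each of the $s+1$ parallel classes by $[s]$, giving $\ell_{i,e}$ the label $e$. Use the classes of $\infty_0$ and $\infty_1$ as rows and columns. The other $s-1$ classes define MOLS of order $s$, and those defined by $\infty_2,\ldots,\infty_{r+1}$ have $A_1,\ldots,A_r$ as their upper left corners. \qed

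A {\em universal sentence} about planes asserts that all choices of a fixed number of points and lines satisfy some Boolean combination of incidences and equalities. The theorems of Desargues and Pappus are of this form. The next corollary says that finiteness forces no new theorem of this kind.

\begin{corollary}\label{cor:universal}
A universal sentence holds in all finite projective planes if and only if it holds in all projective planes.
\end{corollary}

\proof Suppose that the sentence fails in some projective plane. The points and lines witnessing the failure form a finite partial plane. By Theorem \ref{thm:main}, it has a copy in a finite projective plane, and the sentence fails there too. The other direction is trivial. \qed

\begin{remark}
Conant and Kruckman {\rm\cite{ck}} showed that the theory of existentially closed projective planes has a prime model if and only if every finite partial plane can be embedded in a finite projective plane. By Theorem $\ref{thm:main}$, this theory has a prime model.
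\end{remark}

\section{Concluding remarks}

This paper makes two contributions. The first is a construction for MRD codes of full rank distance with arbitrarily many prescribed entries, obtained from a staircase of traces in the Kantor--Williams semifields (see Construction \ref{con:prescribed}). The second is the resulting answer to the question of Erd\H{o}s and Welsh (see Theorem \ref{thm:main}).

The order of our planes is doubly exponential in the number of flags, since each flag triples the degree of the field. Lemma \ref{lem:limit} rules out a polynomial bound for translation planes. We do not know whether a singly exponential bound can be achieved.

Our planes have even order, and the proof of Theorem \ref{thm:kw} depends on characteristic $2$. It remains open whether every finite partial plane can also be embedded in a plane of odd order.

\appendix
\section{Appendix}\label{app-A}

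\textbf{Proof of Theorem \ref{thm:kw}}~~The argument is that of \cite{kw}. Since squaring and the traces are additive, $x*w$ is additive in each variable. Suppose that $x*w=0$, and set $z=xw$. Multiplying (\ref{eq:kw}) by $x$ gives
\begin{equation}\label{eq:zero}
z^2+\sum_{i=1}^NR_i=0,\qquad{\rm where}\quad R_i=T_i(\zeta_ix)\,z+\zeta_ix\,T_i(z).
\end{equation}
As $T_i$ is $F_i$-linear, $T_i(R_i)=2\,T_i(\zeta_ix)T_i(z)=0$. By (\ref{eq:trace}), it follows that
\begin{equation}\label{eq:cancel}
T_j(R_i)=0\qquad{\rm for}\ i\leq j.
\end{equation}

We show that $T_j(z)=0$ for $j=N,N-1,\ldots,0$. Applying $T_N$ to (\ref{eq:zero}) and using (\ref{eq:cancel}) gives $T_N(z)^2=0$.

Now let $0\leq j<N$, and assume that $T_i(z)=0$ for $j<i\leq N$. Then $R_i=T_i(\zeta_ix)z$ for these $i$, so
$$\sum_{i=j+1}^NR_i=\lambda z,\qquad{\rm where}\quad\lambda=\sum_{i=j+1}^NT_i(\zeta_ix)\in F_{j+1}.$$
Applying $T_j$ to (\ref{eq:zero}) and using (\ref{eq:cancel}) gives
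$$T_j(z)^2+\lambda\,T_j(z)=0.$$
Thus $T_j(z)\in\{0,\lambda\}\subseteq F_{j+1}$. By (\ref{eq:trace}),
$$T_j(z)=T_{j+1}(T_j(z))=T_{j+1}(z)=0.$$

The case $j=0$ says that $xw=z=0$. Hence $x=0$ or $w=0$. \qed

\end{document}
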